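\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\ddb}{\sqrt{-1}\partial\overline\partial}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\dv}{\operatorname{div}}

\title[Arithmetic positivity of the canonical bundle]{On the Arithmetic Positivity of the Canonical Bundle and Finiteness for Modular Heights}
\author{Claude}
\date{Autonomous unpublished manuscript}

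\begin{document}

\begin{abstract}
We study the relative canonical bundle of an arithmetic variety of general type, endowed with its K\"ahler--Einstein metric. We prove that the height of every algebraic point is at least a positive multiple of the height of the moduli point of the variety, minus a constant. Both constants depend only on the dimension and the volume. The same bound holds for Odaka's modular height, so that Faltings' finiteness theorem extends to varieties of general type of any dimension. No stable reduction or minimal model program in mixed characteristic is assumed.
\end{abstract}

\maketitle
\tableofcontents

Two theorems of Faltings express the positivity of the canonical bundle over a ring of integers. The first says that there are only finitely many principally polarized abelian varieties of given dimension, bounded degree and bounded Faltings height, up to isomorphism over $\Qb$ \cite{Fal83}. The second says that the dualizing sheaf of a semistable arithmetic surface of genus at least two is nef for the Arakelov metric \cite{Fal84}. Odaka \cite{Oda18} extended the Faltings height to arbitrary polarized varieties, and this \emph{modular height} was studied further by Andreasson and Berman \cite{AB24}. It is natural to ask whether the two theorems have analogs for varieties of general type. As far as we know, this was open in every dimension $n\geq 2$. We prove the analog of the first theorem, and the analog of the second one up to a uniform rescaling of the metric.

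Fix an integer $n\geq 1$ and a rational number $v>0$. Let $M$ be the coarse moduli space of canonical models $X$ with $\dim X=n$ and $K_X^n=v$. Let $h_M\geq 0$ be the absolute logarithmic Weil height given by an immersion of $M$ into a projective space. If $\cX$ is a normal model of $X$ over a ring of integers, then $\overline K_{\cX}$ denotes its relative canonical class together with the K\"ahler--Einstein metrics. Precise definitions are in Section \ref{s-prel}.

\begin{theorem}\label{t-points}
There are constants $\varepsilon, C>0$, depending only on $n$, $v$ and the choice of $h_M$, with the following property. Let $X$ be a canonical model of dimension $n$ and volume $v$ over a number field $F\subset\Qb$. Let $\cX$ be a normal model of $X$ over $\OO_F$ such that $K_{\cX}$ is $\Q$-Cartier. Then
\[h_{\overline K_{\cX}}(x)\geq \varepsilon\, h_M(X)-C\qquad\text{for all }x\in X(\Qb).\]
\end{theorem}

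Suppose in particular that $K_{\cX}$ is nef on the fibers of $\cX$. Then $\overline K_{\cX}$ is nef as soon as $h_M(X)\geq C/\varepsilon$. It is nef for every $X$ once the metric is multiplied by a suitable constant depending only on $n$ and $v$.

Our second result concerns the stable modular height $h_{\rm mod}(X)$. This is an infimum over all finite extensions of $F$ and all polarized normal models (Definition \ref{d-mod}).

\begin{theorem}\label{t-mod}
With the same constants, every canonical model $X$ over $\Qb$ of dimension $n$ and volume $v$ satisfies
\[h_{\rm mod}(X)\geq \varepsilon\, h_M(X)-C.\]
In particular, if $K_{\cX}$ is $\Q$-Cartier and nef on the fibers, then
\[\overline K_{\cX}^{\,n+1}\geq (n+1)\,[F:\Q]\,v\,\big(\varepsilon\, h_M(X)-C\big).\]
\end{theorem}

\begin{corollary}\label{c-fin}
Fix $n$, $v$ and real numbers $d$, $B$. Consider the canonical models $X$ of dimension $n$ and volume $v$ defined over number fields $F$ of degree at most $d$. Up to isomorphism over $\Qb$, there are only finitely many
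\begin{enumerate}
\item such $X$ with $h_{\rm mod}(X)\leq B$, and
\item pairs $(X,x)$ with $x\in X(F)$ and $h_{\overline K_{\cX}}(x)\leq B$ for some $\cX$ as in Theorem \ref{t-points}.
\end{enumerate}
\end{corollary}

Our constants are not explicit, and we do not know whether $C$ can be chosen independently of $v$.

Let us describe what was known. Bost \cite{Bos94} and Zhang \cite{Zha96} gave lower bounds for the heights of Chow semistable projective varieties. For curves, much finer positivity statements are due to Yuan \cite{Yua21}. In higher dimension the geometric side of the problem is well understood. Direct images of pluricanonical bundles are big for families of maximal variation \cite{Vie83,Kol87}, and the CM line bundle is ample on the moduli space of stable varieties \cite{PX17}. The degeneration of K\"ahler--Einstein potentials at the boundary of that space was analyzed by Song, Sturm and Wang \cite{SSW20}.

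The difficulty in passing from these results to heights lies at the finite places. For curves and abelian varieties, semistable reduction is used to compare a given model with the pull-back of a universal family. No such tool is available for general $n$, and the primes one would have to discard cannot be neglected, since their contribution to the height is unbounded.

We replace it by an algebraic identity. On each stratum of $M$ we find pluricanonical forms which vanish along an ample divisor of the base and satisfy monic equations whose coefficients are polynomials, over a ring of integers, in forms of the shape
\[\dlog g_1\wedge\dots\wedge\dlog g_n\]
(Proposition \ref{p-family}). Only weak semistable reduction in characteristic zero is needed to find these equations, but they can then be read at every place. At a finite place, a logarithmic form has no pole along a vertical divisor of \emph{any} normal model, wild or not (Lemma \ref{l-dlog}). At an archimedean place, logarithmic forms make up the Monge--Amp\`ere measure of a metric with small cone angles. This yields a subsolution of the K\"ahler--Einstein equation, also on singular fibers, and a loss smaller than any power of the distance to the boundary (Proposition \ref{p-arch}). As in \cite{Fal83}, such a loss is absorbed by an ample height.

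\section{Preliminaries}\label{s-prel}

\subsection{Canonical models and their families}
A \emph{canonical model} over a field of characteristic zero is a geometrically integral normal projective variety $X$ with canonical singularities and $K_X$ ample. Those of dimension $n$ and volume $v$ form a bounded family \cite{HM06,Tak06}. They have finite automorphism groups and a quasi-projective coarse moduli space $M$ over $\Q$; see \cite{Vie95,Kol23,Fuj18}. If $X$ is defined over $F$, then so is its point in $M$. The space $M$ is the image of a locally closed subscheme of a Hilbert scheme. By taking general linear sections, we see that every irreducible subvariety of $M_{\Qb}$ is dominated, generically finitely, by the base of a family of canonical models.

We will use the next two results over $\Qb$.

\begin{theorem}[{\cite[Theorem 0.3, Lemma 6.1]{AK00}}]\label{t-AK}
Let $V_0\to W_0$ be a surjective morphism of projective varieties with geometrically integral generic fiber. There are a projective alteration $W\to W_0$ and a projective modification $V'$ of the main component of $V_0\times_{W_0}W$ such that $f:V'\to W$ is weakly semistable. This means that $W$ is smooth and that $f$ is equidimensional, has reduced fibers, and is toroidal for toroidal structures $U_W\subset W$ and $U=f^{-1}(U_W)\subset V'$. The variety $V'$ has rational Gorenstein singularities.
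\end{theorem}

\begin{theorem}[{\cite{Kol87}, \cite[Theorem 3.5]{Vie83}}]\label{t-KV}
Let $f:V\to W$ be a surjective morphism of smooth projective varieties with connected fibers. Suppose that the general fiber is of general type and that $f$ has maximal variation. Let $A$ be ample on $W$. Then for every sufficiently divisible $k>0$ there is $\nu>0$ such that
$({\rm Sym}^{\nu}f_*\omega_{V/W}^{k})^{\vee\vee}\otimes A^{-1}$
is generically generated by global sections.
\end{theorem}

By passing to a resolution, the same holds if $V$ has canonical singularities.

\subsection{K\"ahler--Einstein metrics}
Let $X$ be a canonical model over $\C$. If $s=\varphi\,(dz_1\wedge\dots\wedge dz_n)^m$ in local coordinates on $X_{\rm reg}$, we put
\[|s|^{2/m}=|\varphi|^{2/m}\prod_j\sqrt{-1}\,dz_j\wedge d\bar z_j.\]
Other homogeneous expressions in pluricanonical forms and volume forms are read in the same way. By \cite{EGZ09,CGZ13} there is a unique smooth positive volume form $\mu$ on $X_{\rm reg}$ such that $\omega=\ddb\log\mu$ is K\"ahler, $\omega^n=\mu$, and
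\[\|s\|^2=\big(|s|^{2/m}/\mu\big)^m\]
extends to a continuous metric on $mK_X$ whenever $mK_X$ is Cartier. This metric is a uniform limit of smooth semipositive metrics. For smooth $X$ it is the metric of Aubin and Yau. We need the following standard form of the Schwarz lemma.

\begin{lemma}\label{l-schwarz}
Let $\nu$ be a smooth positive volume form on a dense Zariski open subset $X^\circ\subset X_{\rm reg}$ such that $\nu/\mu$ is bounded. If $\ddb\log\nu\geq0$ and $(\ddb\log\nu)^n\geq c\,\nu$ for a constant $c>0$, then $c\,\nu\leq\mu$.
\end{lemma}
\begin{proof}
Choose $0\neq e\in H^0(X,lK_X)$ vanishing on $X\setminus X^\circ$. For $\tau>0$, the function $u=\log(\nu/\mu)+\tau\log\|e\|^2$ attains its maximum at some point $x$ of $X\setminus\{e=0\}$. At $x$ we have $0\leq \ddb\log\nu\leq(1+\tau l)\omega$, and therefore $c\,\nu\leq(1+\tau l)^n\mu$. Hence
\[u\leq n\log(1+\tau l)-\log c+\tau\sup\log\|e\|^2\]
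on $X\setminus\{e=0\}$. Let $\tau\to0$ and conclude by continuity.
\end{proof}

\subsection{Heights}
Let $X$ be a canonical model over a number field $F$. A \emph{normal model} of $X$ is a normal integral scheme $\cX$, flat and projective over $\OO_F$, with generic fiber $X$. On the regular locus of $\cX$ the structure morphism is a local complete intersection, so the relative dualizing sheaf $\omega_{\cX}$ is invertible there. We write $K_{\cX}$ for its class and $\omega_{\cX}^{[m]}$ for the reflexive extension of its $m$-th power.

Let $\cL$ be a $\Q$-line bundle on $\cX$ whose generic fiber is identified with $K_X$. We denote by $\overline\cL$ this bundle with the K\"ahler--Einstein metric at each archimedean place. The model defines a norm $\|\cdot\|_w$ at each finite place $w$. For a finite extension $F'$ of $F$ and $x\in X(F')$, we have
\[h_{\overline\cL}(x)=-\frac1m\sum_w n_w\log\|s(x)\|_w,\qquad n_w=\frac{[F'_w:\Q_w]}{[F':\Q]},\]
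where $w$ runs over the places of $F'$ and $s$ generates $mK_X$ at $x$. Consequently, if $t=(t_j)$ is a finite set of sections generating $mK_X$, then
\begin{equation}\label{e-height}
m\,h_{\overline\cL}(x)=h(t(x))-\sum_wn_w\log\max_j\|t_j(x)\|_w .
\end{equation}
Here $h$ is the standard Weil height on projective space.

A nonzero section $s$ of $mK_X$ is a rational section of both $\omega_{\cX}^{[m]}$ and $m\cL$. The vertical Weil $\Q$-divisor
\[K_{\cX}-\cL:=\tfrac1m\big(\dv_\omega(s)-\dv_{\cL}(s)\big)\]
does not depend on $s$. Intersection numbers on the fiber over a prime $\mathfrak p$ are weighted by $\log\#(\OO_F/\mathfrak p)$.

\begin{defn}\label{d-mod}
Suppose that $\cL$ is nef on the fibers of $\cX$. We set
\[h(\cX,\cL)=\frac1{[F:\Q]\,v}\left(\frac{\overline\cL^{\,n+1}}{n+1}+(K_{\cX}-\cL)\cdot\cL^n\right).\]
The \emph{stable modular height} $h_{\rm mod}(X)$ is the infimum of these numbers over all forms of $X_{\Qb}$ over number fields and all such pairs $(\cX,\cL)$.
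\end{defn}

Up to normalization, $h(\cX,\cL)$ is the modular height of \cite{Oda18} evaluated at the K\"ahler--Einstein metric. For smooth $X$ this is its minimum over all metrics, because it depends on the metric through the Mabuchi functional. If $\cL=K_{\cX}$, we obtain the normalized self-intersection of $\overline K_{\cX}$.

We recall two inequalities. Let $\cL_1,\dots,\cL_{n-1}$ be nef on the fibers and let $D$ be a vertical $\Q$-Cartier divisor. Then
\begin{equation}\label{e-hodge}
D^2\cdot\cL_1\cdots\cL_{n-1}\leq0
\end{equation}
by Zariski's lemma; see \cite[Theorem 2.1]{YZ17}. If $\cL$ is as in Definition \ref{d-mod}, then Zhang's theorem on successive minima \cite[Theorem 1.10]{Zha95} gives
\begin{equation}\label{e-zhang}
\frac{\overline\cL^{\,n+1}}{(n+1)[F:\Q]\,v}\geq\inf_{x\in X(\Qb)}h_{\overline\cL}(x).
\end{equation}

\subsection{Integral dependence}
Let $u,u_1,\dots,u_r$ be elements of a one-dimensional vector space over a field $\mathbb K$, with the $u_i$ not all zero. Let $\Lambda\subset\mathbb K$ be a subring. We say that $u$ is \emph{$\Lambda$-integral over} the $u_i$ if $P(u,u_1,\dots,u_r)=0$ for some homogeneous $P\in\Lambda[T,T_1,\dots,T_r]$ of degree $d\geq1$ in which $T^d$ has coefficient $1$. Over $\C$, such an equation bounds $|u|$ by $\max|u_i|$ times the sum of the absolute values of the coefficients of $P$. To compare the values of a valuation on such elements we choose any basis of the vector space. The next two lemmas are well known.

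\begin{lemma}\label{l-int}
Let $\kappa\subset\mathbb K$ be a subfield. If $w(u)\geq\min_iw(u_i)$ for every valuation $w$ of $\mathbb K$ trivial on $\kappa$, then $u$ is $\kappa$-integral over the $u_i$.
\end{lemma}
\begin{proof}
Let $Z\subset\PP^r_\kappa$ be the closure of the image of the $\mathbb K$-point $(u:u_1:\dots:u_r)$, and let $p=(1:0:\dots:0)$. If $p\in Z$, then a valuation ring of $\mathbb K$ dominating $\OO_{Z,p}$ gives $w(u_i)>w(u)$ for all $i$, a contradiction. So some form vanishes on $Z$ and not at $p$.
\end{proof}

\begin{lemma}[\L ojasiewicz gradient inequality]\label{l-grad}
Let $u\neq0$ be a regular function on a smooth variety $T$ over a field $\kappa$ of characteristic zero. Let $\mathfrak j$ be the ideal generated by the coefficients of $du$. There is a rational number $\gamma>0$ such that $w(\mathfrak j)\leq(1-\gamma)\,w(u)$ for every valuation $w$, trivial on $\kappa$, which is centered at a point of $\{u=0\}$.
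\end{lemma}
\begin{proof}
We may assume that $u$ is not a unit. Let $\pi:T'\to T$ be a resolution on which $(u)+\mathfrak j$ becomes $\OO_{T'}(-G)$, and write $\dv(\pi^*u)=\sum d_EE$. The form $\pi^*du$ vanishes along $E$ to order exactly $d_E-1$. Hence $G\leq(1-\gamma)\dv(\pi^*u)$ for $\gamma=1/\max d_E$. It follows that $\min\{w(u),w(\mathfrak j)\}\leq(1-\gamma)w(u)<w(u)$.
\end{proof}

\section{Logarithmic forms on arithmetic varieties}

The following lemma is a version of the fact that logarithmic forms have norm at most one for Temkin's K\"ahler seminorm \cite{Tem16}. We give a direct proof.

\begin{lemma}\label{l-dlog}
Let $\cX$ be a normal model of $X$ and let $g_1,\dots,g_n\in F(X)^*$. Then $\dlog g_1\wedge\dots\wedge\dlog g_n$ is a regular section of $\omega_{\cX}$ at the generic point $\xi$ of every vertical prime divisor.
\end{lemma}
\begin{proof}
Let $R=\OO_{\cX,\xi}$, let $t$ be a uniformizer of $R$, and let $\pi$ be a uniformizer of $\OO_F$ at the prime below $\xi$. The residue field of $R$ has transcendence degree $n$ over a finite field, so it is separably generated. Let $y_1,\dots,y_n\in R$ lift a separating transcendence basis. By the conormal sequence and Nakayama's lemma, $dt,dy_1,\dots,dy_n$ generate $\Omega_{R/\OO_F}$.

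Thus $(t,y)$ defines a map to $\mathbb A^{n+1}_{\OO_F}$ which is unramified at $\xi$. Locally it factors as a closed immersion followed by an \'etale morphism. So $R$ is a quotient of a regular local ring $B$ of dimension two, with maximal ideal $(\pi,t)$, on which $t,y_1,\dots,y_n$ are \'etale coordinates over $\OO_F$. Choose a unit $u\in B$ and $e\geq1$ such that $f=\pi-ut^e$ maps to zero in $R$. Since $f\notin(\pi,t)^2$, we have $R=B/(f)$.

By adjunction, $\omega_{\cX,\xi}$ has a generator $\eta$ such that
\[dy_1\wedge\dots\wedge dy_n=\pm\frac{\partial f}{\partial t}\,\eta,\qquad
dt\wedge\bigwedge_{j\neq i}dy_j=\pm\frac{\partial f}{\partial y_i}\,\eta=\mp t^e\frac{\partial u}{\partial y_i}\,\eta .\]
Hence both $\bigwedge^n\Omega_{R/\OO_F}$ and $\dlog t\wedge\bigwedge^{n-1}\Omega_{R/\OO_F}$ map into $R\eta$. Each $g_i$ is a unit of $R$ times a power of $t$, and the lemma follows.
\end{proof}

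\begin{lemma}\label{l-base}
Let $F'/F$ be a finite extension, let $\cX'$ be the normalization of $\cX\otimes\OO_{F'}$, and let $p:\cX'\to\cX$ be the induced finite morphism. Then $\omega_{\cX'}\subset p^*\omega_{\cX}$ in codimension one. Consequently,
\begin{enumerate}
\item $h(\cX',p^*\cL)\leq h(\cX,\cL)$, and
\item if $mK_{\cX}$ is Cartier, then $\omega_{\cX'}^{[m]}\subset p^*\omega_{\cX}^{[m]}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Over the regular locus of $\cX$, the dualizing sheaf commutes with base change, and normalization multiplies it by the conductor ideal. The preimage of this locus contains all the points of codimension one of $\cX'$. This proves the first assertion, and (2) follows because $\cX'$ is normal. We also get $K_{\cX'}-p^*\cL\leq p^*(K_{\cX}-\cL)$. As $\cL$ is nef on the fibers, the projection formula gives (1).
\end{proof}

\section{Pluricanonical forms in families of maximal variation}

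Let $Y\to S$ be a family of relative dimension $n$ and let $a_0,\dots,a_N$ be nonzero sections of a line bundle on $Y$. For $I=\{i_0<\dots<i_n\}\subset\{0,\dots,N\}$, we define the rational relative $n$-form
\[\theta_I=\dlog\frac{a_{i_1}}{a_{i_0}}\wedge\dots\wedge\dlog\frac{a_{i_n}}{a_{i_0}} .\]
Since $\dlog(a_p/a_q)=\dlog(a_p/a_0)-\dlog(a_q/a_0)$, any product of $n$ forms $\dlog(a_p/a_q)$ is an integral linear combination of the $\theta_I$.

\begin{proposition}\label{p-family}
Let $Z\subset M_{\Qb}$ be an irreducible closed subvariety. Over some number field $k$ there exist
\begin{itemize}
\item a smooth affine variety $S$ and a projective family $Y\to S$ of canonical models, which induces a dominant morphism $S_{\Qb}\to Z$,
\item an immersion $z=(z_0:\dots:z_e):S\to\PP^e$ with $z_i\in\OO(S)$ and $z_0=1$,
\item positive integers $m,l,\rho$ with $m\mid l$, and
\item sections $s_0,\dots,s_r$ generating $mK_{Y/S}$ and $a_0,\dots,a_N$ generating $lK_{Y/S}$, none of which vanishes identically on a fiber,
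\end{itemize}
such that the sections $t_{ij}=z_is_j$ have the following properties.
\begin{enumerate}
\item[\rm(a)] Each $t_{ij}$ is $\OO_k$-integral over the $\theta_I^m$.
\item[\rm(b)] Each $t_{ij}^{\rho}\,a_p/a_q$ is $\OO(S)$-integral over the $\theta_I^{m\rho}$.
\item[\rm(c)] Each $a_p$ is $\OO(S)$-integral over the $t_{ij}^{l/m}$, and each $t_{ij}^{l/m}$ is $\OO(S)$-integral over the $a_p$.
\end{enumerate}
\end{proposition}

\begin{proof}
We work over $\Qb$ and descend the finitely many data to a number field at the end. Since we may shrink $S$, it is enough to construct the sections on the generic fiber, and to prove (b) and (c) with coefficients in the function field of $S$.

\medskip
\noindent\emph{Step 1: the sections $s_j$.} Take a family of canonical models whose base dominates $Z$ generically finitely. Birational canonical models are isomorphic, so it has maximal variation. We compactify it and apply Theorem \ref{t-AK} to obtain $f:V'\to W$. Let $\eta$ be the generic point of $W$, let $S\subset U_W$ be a small affine open subset, and let $Y\to S$ be the induced family of canonical models. Then $V'_\eta\to Y_\eta$ is a resolution, and the two varieties have the same pluricanonical forms.

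Let $A$ be very ample on $W$. We apply Theorem \ref{t-KV} with an exponent $k_0$ for which $k_0K_{Y_\eta}$ is Cartier and base point free, and we put $m=k_0\nu$. The morphism $f$ is flat, so $f_*\omega_{V'/W}^m$ is reflexive. Multiplication therefore gives sections
\[s_0,\dots,s_r\in H^0\big(V',\omega_{V'/W}^m\otimes f^*A^{-1}\big)\]
which generate $mK_{Y_\eta}$. (If $W$ is a point, their existence is clear.) Let $z_0,\dots,z_e$ be a basis of $H^0(W,A)$. We may assume that $z_0$ has no zero on $S$, and we use it to trivialize $A$ there. The forms $t_{ij}=z_is_j$ are global sections of $\omega_{V'/W}^m$.

\medskip
\noindent\emph{Step 2: the sections $a_p$.} The fibers of $f$ are reduced, so the toroidal boundary of $V'$ is the pull-back of the boundary of $W$. Hence $\omega_{V'/W}$ is the determinant of the locally free sheaf of relative logarithmic differentials. It is thus a quotient of the sheaf of logarithmic $n$-forms on $V'$.

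Let $V\to V'$ be a projective resolution which is an isomorphism over $U$ and such that $\Delta=V\setminus U$ has simple normal crossings. In toric charts, the logarithmic differentials of $V'$ are generated by $\dlog$ of functions invertible on $U$. So they pull back to logarithmic differentials on $(V,\Delta)$.

We cover $V$ by finitely many affine open sets $V_\alpha$ on which $\Omega_V^1(\log\Delta)$ is generated by finitely many forms $\dlog g$, with $g$ invertible on $V_\alpha\cap U$. One may take local equations of the components of $\Delta$, together with the functions $1+y$ for the remaining local coordinates $y$. We call these the chart functions. On $V_\alpha$, each $t_{ij}$ is a combination with regular coefficients of $m$-fold products of forms
\[\theta_g=\dlog g_1\wedge\dots\wedge\dlog g_n ,\]
where $g_1,\dots,g_n$ are chart functions of $V_\alpha$.

Since $K_{Y_\eta}$ is ample, we can write all the chart functions as $a_p/a_0$, with $a_p\in H^0(Y_\eta,lK_{Y_\eta})$ for a multiple $l$ of $m$. We add further sections so that the $a_p$ generate $lK_{Y_\eta}$. Each nonzero $\theta_g$ is then equal to some $\pm\theta_I$.

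\medskip
\noindent\emph{Step 3: proof of} (a) \emph{and} (c). A valuation $w$ of $\Qb(V)$ which is trivial on $\Qb$ has its center in some $V_\alpha$. By Step 2, $w(t_{ij})\geq\min_Iw(\theta_I^m)$. Lemma \ref{l-int} shows that $t_{ij}$ is $\Qb$-integral over the $\theta_I^m$. After multiplying all the $s_j$ by one sufficiently divisible integer, the coefficients of these equations become algebraic integers. This is (a).

The $a_p$ and the $t_{ij}^{l/m}$ generate the same line bundle on the projective variety $Y_\eta$. Thus (c) follows from Lemma \ref{l-int} with $\kappa=\Qb(W)$.

\medskip
\noindent\emph{Step 4: proof of} (b). We cover $V_\eta\subset U$ by finitely many open sets $T$, on each of which some $a_{p_0}$ has no zero and some $\dlog g_1,\dots,\dlog g_n$ form a basis of $\Omega^1_{V_\eta}$. Let $\gamma>0$ satisfy Lemma \ref{l-grad} for all these sets $T$ and all the functions $a_q/a_{p_0}$ on them. Choose $\rho$ with $m\rho\gamma\geq1$.

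Let $w$ be a valuation trivial on $\Qb(W)$, centered on $T$. We use $\theta_g$ as a basis of the $n$-forms, so that $w(t_{ij})\geq0$. Put $u=a_q/a_{p_0}$. We claim that
\begin{equation}\label{e-pole}
\min_Iw(\theta_I)\leq-\gamma\,w(u).
\end{equation}
If $w(u)=0$, this holds because $\theta_g=\pm\theta_I$ for some $I$. Otherwise $u$ vanishes at the center of $w$. Writing $du=\sum u_i\dlog g_i$, we have
\[\dlog u\wedge\bigwedge_{j\neq i}\dlog g_j=\pm\frac{u_i}{u}\,\theta_g .\]
The left side is an integral combination of the $\theta_I$, and $\min_i w(u_i)\leq(1-\gamma)w(u)$ by Lemma \ref{l-grad}. This proves \eqref{e-pole}. Since $a_p/a_{p_0}$ is regular on $T$, we conclude that
\[w\big(t_{ij}^\rho\,a_p/a_q\big)\geq-w(u)\geq-m\rho\gamma\,w(u)\geq\min_Iw(\theta_I^{m\rho}).\]
Now (b) follows from Lemma \ref{l-int}.
\end{proof}

Note that $Y\to S$ is smooth at the generic point of each fiber, and that the $a_p$ are nonzero there. Therefore the equations in (a)--(c) can be restricted to every fiber.

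\section{A lower bound for the K\"ahler--Einstein volume form}

We keep the notation of Proposition \ref{p-family}. Fix generators $y_1,\dots,y_c$ of the $k$-algebra $\OO(S)$ and an embedding $k\subset\C$. For $b\in S(\C)$, put
\[R(b)=\max\{2,|y_1(b)|,\dots,|y_c(b)|\}.\]

\begin{proposition}\label{p-arch}
For every $\delta>0$ there is a constant $C_\delta$ such that, for all $b\in S(\C)$, the K\"ahler--Einstein metric of $Y_b$ satisfies
\[\sup_{Y_b}\max_{i,j}\|t_{ij}\|\leq C_\delta\,R(b)^\delta .\]
\end{proposition}

\begin{proof}
Write $X=Y_b$ and $R=R(b)$, and let $\beta\in(0,1)$ be a small parameter. The constants $A_1,A_2,\dots$ below are independent of $b$ and $\beta$. The positive constant $c_\beta$ is independent of $b$ and may change from line to line.

On $X^\circ=X_{\rm reg}\setminus\{a_0\cdots a_N=0\}$, consider the volume forms
\[\Theta=\Big(\sum_{i,j}|t_{ij}|^2\Big)^{1/m},\qquad
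\Psi=\Big(\sum_p|a_p|^{2\beta}\Big)^{1/(l\beta)},\qquad
J=\sum_I|\theta_I|^2,\]
and the function $Q=\min_p|a_p|^2/\max_p|a_p|^2\in(0,1]$. Every element of $\OO(S)$ is bounded by a power of $R$. So (a), (b) and (c) give, in this order,
\begin{equation}\label{e-three}
\Theta\leq A_1J,\qquad
\Theta\leq R^{A_2}Q^{1/(m\rho)}J,\qquad
R^{-A_3}\Theta\leq\Psi\leq c_\beta^{-1}R^{A_3}\Theta .
\end{equation}
Assume that $\lambda=(n+1)m\rho\beta\leq1$. The geometric mean of the first two inequalities, with weights $1-\lambda$ and $\lambda$, is
\begin{equation}\label{e-interp}
Q^{(n+1)\beta}J\geq c_\beta R^{-A_4\beta}\,\Theta .
\end{equation}

Let $\chi=\ddb\log\sum_p|a_p|^{2\beta}$. Locally on $X^\circ$ this is the pull-back of the Fubini--Study form by $(a_0^\beta:\dots:a_N^\beta)$. The Cauchy--Binet formula gives
\[\chi^n=n!\,\beta^{2n}\sum_I\Big(\prod_{i\in I}\frac{|a_i|^{2\beta}}{\sum_p|a_p|^{2\beta}}\Big)|\theta_I|^2 .\]
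Each factor of the product is at least $Q^\beta/(N+1)$, so
\begin{equation}\label{e-MA}
\chi^n\geq c_\beta\,Q^{(n+1)\beta}J .
\end{equation}

Now let $\nu=\Theta^{1-\beta}\Psi^\beta$. By \eqref{e-three},
\begin{equation}\label{e-nu}
R^{-A_3\beta}\Theta\leq\nu\leq c_\beta^{-1}R^{A_3\beta}\Theta .
\end{equation}
In particular $\nu/\mu$ is bounded on $X^\circ$. Since $\ddb\log\Theta\geq0$, we have $\ddb\log\nu\geq\chi/l\geq0$. Combining \eqref{e-interp}, \eqref{e-MA} and \eqref{e-nu}, we obtain
\[(\ddb\log\nu)^n\geq c_\beta R^{-(A_3+A_4)\beta}\,\nu .\]
Lemma \ref{l-schwarz} and \eqref{e-nu} now give $\mu\geq c_\beta R^{-(2A_3+A_4)\beta}\Theta$ on $X^\circ$. We have $\sum\|t_{ij}\|^2=(\Theta/\mu)^m$, and the left side is continuous on $X$. The proposition follows by taking $\beta$ small enough.
\end{proof}

\section{Proof of Theorems \ref{t-points} and \ref{t-mod}}

\subsection{The main inequality}
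By Proposition \ref{p-family} and noetherian induction on $M_{\Qb}$, there are finitely many families $Y\to S$ as in that proposition such that every point of $M(\Qb)$ is represented by a fiber of one of them. The constants in this section depend only on these families and on $h_M$.

Let $X$ be a canonical model over $F$ and let $\cX$ be a normal model of $X$. Choose one of the families, a finite extension $F'$ of $F$ containing $k$, a point $b\in S(F')$, and an isomorphism $X_{F'}\cong Y_b$. Let $p:\cX'\to\cX$ be as in Lemma \ref{l-base}.

We regard the $t_{ij}$ as sections of $mK_{X_{F'}}$. By Lemma \ref{l-dlog}, each $\theta_I$ is regular at the generic point of every vertical prime divisor of $\cX'$. The local ring at that point is integrally closed, so (a) implies that
\begin{equation}\label{e-regular}
t_{ij}\in H^0\big(\cX',\omega_{\cX'}^{[m]}\big).
\end{equation}

Let $\cX''$ be the normalization of the closure of the graph of $t=(t_{ij})$ in the product of $\cX'$ with a projective space over $\OO_{F'}$. The $t_{ij}$ have no common zero on $X_{F'}$, so $\cX''$ is again a normal model of $X_{F'}$. Let $\sigma:\cX''\to\cX'$ be the projection, and let $\cN$ be $\frac1m$ times the pull-back of $\OO(1)$. Then $\cN$ extends $K_X$ and is nef on the fibers, and $m\cN$ is generated by the $t_{ij}$.

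\begin{proposition}\label{p-main}
There are constants $\varepsilon,C>0$, independent of $F$, $X$ and $\cX$, such that for all $x\in X(\Qb)$
\[h_{\overline\cN}(x)\geq\varepsilon\,h_M(X)+\frac1m\,h(s(x))-C .\]
\end{proposition}
\begin{proof}
The morphism $z$ is an immersion. Any morphism from $S$ to a projective space is therefore given, on each member of a finite open cover, by forms in $z$. So there is a constant $C_1>0$ such that
\begin{equation}\label{e-compare}
h_M(Y_b)\leq C_1\big(h(z(b))+1\big),\qquad
\sum_{w\mid\infty}n_w\log R_w(b)\leq C_1\big(h(z(b))+1\big).
\end{equation}
Here $R_w(b)$ is the number $R(b)$ computed at the place $w$. For the second inequality, note that the sum is at most $\log2+h(1:y_1(b):\dots:y_c(b))$.

For the norms defined by $\cN$, we have $\max\|t_{ij}(x)\|_w=1$ at every finite place $w$. The point $t(x)$ is the Segre image of $(z(b),s(x))$, and so $h(t(x))=h(z(b))+h(s(x))$. We apply Proposition \ref{p-arch} with $\delta=1/(2C_1)$ to the finitely many embeddings of $k$. Then \eqref{e-height} and \eqref{e-compare} give
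\begin{align*}
m\,h_{\overline\cN}(x)&\geq h(z(b))+h(s(x))-\log C_\delta-\delta\sum_{w\mid\infty}n_w\log R_w(b)\\
&\geq\tfrac12h(z(b))+h(s(x))-\log C_\delta-\tfrac12\\
&\geq\tfrac1{2C_1}h_M(X)+h(s(x))-\log C_\delta-1 .
\end{align*}
As there are finitely many families, the constants can be chosen uniformly.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{t-points}]
By \eqref{e-regular} and Lemma \ref{l-base}(2), applied to a power of $t_{ij}$, we have $\|t_{ij}(x)\|_w\leq1$ at every finite place for the norms defined by $K_{\cX}$. The archimedean metrics of $\overline K_{\cX}$ and $\overline\cN$ are the same. Hence \eqref{e-height} gives
\begin{equation}\label{e-dom}
h_{\overline K_{\cX}}(x)\geq h_{\overline\cN}(x).
\end{equation}
We conclude by Proposition \ref{p-main}, since $h(s(x))\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-mod}]
Let $(\cX,\cL)$ be as in Definition \ref{d-mod}. We also write $\cL$ for its pull-backs to $\cX'$ and $\cX''$. By Lemma \ref{l-base}(1), it is enough to bound $h(\cX',\cL)$ from below.

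Let $D=\cN-\cL$. This is the vertical $\Q$-Cartier divisor on $\cX''$ given by $mD=\dv_{\cN}(t_{ij})-\dv_{\cL}(t_{ij})$ for any nonzero $t_{ij}$. Along the strict transform of a vertical prime divisor of $\cX'$, some $t_{ij}$ generates $m\cN$, while $\dv_\omega(t_{ij})\geq0$ by \eqref{e-regular}. Thus $K_{\cX'}-\cL\geq\sigma_*D$. Since $\cL$ is nef on the fibers, it follows that
\[[F':\Q]\,v\,h(\cX',\cL)\geq\frac{\overline\cL^{\,n+1}}{n+1}+D\cdot\cL^n .\]
The bundles $\overline\cL$ and $\overline\cN$ carry the same metrics. Expanding and using \eqref{e-hodge}, we find
\[\overline\cN^{\,n+1}-\overline\cL^{\,n+1}-(n+1)\,D\cdot\cL^n=\sum_{j=0}^{n-1}(n-j)\,D^2\cdot\cN^j\cdot\cL^{n-1-j}\leq0 .\]
Together with \eqref{e-zhang} and Proposition \ref{p-main}, this shows that
\[h(\cX',\cL)\geq\frac{\overline\cN^{\,n+1}}{(n+1)[F':\Q]\,v}\geq\inf_xh_{\overline\cN}(x)\geq\varepsilon\,h_M(X)-C .\]
The last assertion of the theorem is the case $\cL=K_{\cX}$.
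\end{proof}

\begin{proof}[Proof of Corollary \ref{c-fin}]
In both cases the moduli point of $X$ has bounded degree, and it has bounded height by Theorem \ref{t-mod} or Theorem \ref{t-points}. By Northcott's theorem it lies in a finite set. This proves (1).

For (2), we may now fix one fiber $Y_b$ which is isomorphic to $X$ over $\Qb$. The Galois group of $\Qb$ over $F\cdot k(b)$ acts on the finite set of such isomorphisms. So each of them is defined over an extension of $F\cdot k(b)$ of degree at most $\#{\rm Aut}(Y_{b,\Qb})$, and the image of $x$ in $Y_b$ has bounded degree. By \eqref{e-dom} and Proposition \ref{p-main}, $h(s(x))$ is bounded. The morphism $s:Y_b\to\PP^r$ is finite because $K_{Y_b}$ is ample. A second application of Northcott's theorem leaves finitely many possibilities for $x$.
\end{proof}

\begin{thebibliography}{SSW20}

\bibitem[AK00]{AK00} D. Abramovich, K. Karu, \emph{Weak semistable reduction in characteristic 0}, Invent. Math. 139 (2000).

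\bibitem[AB24]{AB24} R. Andreasson, R. J. Berman, \emph{Canonical heights, periods and the Hurwitz zeta function}, arXiv preprint (2024).

\bibitem[Bos94]{Bos94} J.-B. Bost, \emph{Semi-stability and heights of cycles}, Invent. Math. 118 (1994).

\bibitem[CGZ13]{CGZ13} D. Coman, V. Guedj, A. Zeriahi, \emph{Extension of plurisubharmonic functions with growth control}, J. Reine Angew. Math. 676 (2013).

\bibitem[EGZ09]{EGZ09} P. Eyssidieux, V. Guedj, A. Zeriahi, \emph{Singular K\"ahler--Einstein metrics}, J. Amer. Math. Soc. 22 (2009).

\bibitem[Fal83]{Fal83} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983).

\bibitem[Fal84]{Fal84} G. Faltings, \emph{Calculus on arithmetic surfaces}, Ann. of Math. 119 (1984).

\bibitem[Fuj18]{Fuj18} O. Fujino, \emph{Semipositivity theorems for moduli problems}, Ann. of Math. 187 (2018).

\bibitem[HM06]{HM06} C. Hacon, J. McKernan, \emph{Boundedness of pluricanonical maps of varieties of general type}, Invent. Math. 166 (2006).

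\bibitem[Kol87]{Kol87} J. Koll\'ar, \emph{Subadditivity of the Kodaira dimension: fibers of general type}, Algebraic geometry, Sendai 1985, Adv. Stud. Pure Math. 10 (1987).

\bibitem[Kol23]{Kol23} J. Koll\'ar, \emph{Families of varieties of general type}, Cambridge Tracts in Math. 231 (2023).

\bibitem[Oda18]{Oda18} Y. Odaka, \emph{Canonical K\"ahler metrics and arithmetics: generalizing Faltings heights}, Kyoto J. Math. 58 (2018).

\bibitem[PX17]{PX17} Z. Patakfalvi, C. Xu, \emph{Ampleness of the CM line bundle on the moduli space of canonically polarized varieties}, Algebr. Geom. 4 (2017).

\bibitem[SSW20]{SSW20} J. Song, J. Sturm, X. Wang, \emph{Continuity of the Weil--Petersson potential}, arXiv preprint (2020).

\bibitem[Tak06]{Tak06} S. Takayama, \emph{Pluricanonical systems on algebraic varieties of general type}, Invent. Math. 165 (2006).

\bibitem[Tem16]{Tem16} M. Temkin, \emph{Metrization of differential pluriforms on Berkovich analytic spaces}, Nonarchimedean and tropical geometry, Simons Symposia, Springer (2016).

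\bibitem[Vie83]{Vie83} E. Viehweg, \emph{Weak positivity and the additivity of the Kodaira dimension II: the local Torelli map}, Classification of algebraic and analytic manifolds, Progr. Math. 39 (1983).

\bibitem[Vie95]{Vie95} E. Viehweg, \emph{Quasi-projective moduli for polarized manifolds}, Springer (1995).

\bibitem[Yua21]{Yua21} X. Yuan, \emph{Arithmetic bigness and a uniform Bogomolov-type result}, arXiv preprint (2021).

\bibitem[YZ17]{YZ17} X. Yuan, S.-W. Zhang, \emph{The arithmetic Hodge index theorem for adelic line bundles}, Math. Ann. 367 (2017).

\bibitem[Zha95]{Zha95} S.-W. Zhang, \emph{Small points and adelic metrics}, J. Algebraic Geom. 4 (1995).

\bibitem[Zha96]{Zha96} S.-W. Zhang, \emph{Heights and reductions of semi-stable varieties}, Compositio Math. 104 (1996).

\end{thebibliography}

\end{document}
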